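# Targeted Fusion in Banach Spaces: Sharp Bounds for Metric Markov Cotype and a Characterization of Superreflexivity

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the smallest value of a targeted fused penalty when the classes take values in a Banach space. The worst case of this value, relative to the local spread of the targets, is Ball's metric Markov cotype constant. We show that it can be of order $\sqrt{\log n}$ for $n$-dimensional subspaces of $\ell_1$. This answers a question of Mendel and Naor, whose lower bound was $(\log n)^{1/4}$, and shows that the linear fused ridge estimator is optimal in the worst case. We then prove that a Banach space is superreflexive if and only if each of its closed subspaces has finite metric Markov cotype. The same construction gives a space of type 2 with no finite metric Markov cotype. It also gives a space of cotype 2 and nontrivial type into which Lipschitz maps from subsets of Hilbert space do not extend.

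## 1. Introduction

Suppose that classes $g=1,\dots,G$ have targets $x_g$ in a real Banach space $X$. The classes are linked by a stochastic matrix $A$ that is reversible relative to a probability vector $\pi$. We seek a fit $y_1,\dots,y_G\in X$ that makes

$$
\sum_g\pi_g\|y_g-x_g\|^q+t\sum_{g,h}\pi_ga_{gh}\|y_g-y_h\|^q \tag{1}
$$

small. Here $q\ge2$ and $t\in\mathbb N$. The first term shrinks each class towards its target, and the second fuses linked classes. The space has *metric Markov cotype $q$* if (1) can always be made at most a constant times the spread of the targets along $t$ steps of the chain.

This property is the hypothesis on the range in Ball's Lipschitz extension theorem. We determine how badly it can fail in subspaces of $\ell_1$, and which spaces pass it on to all their subspaces.

### 1.1 Related Literature

Ball (1992) introduced Markov type and cotype to obtain a nonlinear version of the extension theorem of Maurey (1974). By Ball (1992) and Mendel and Naor (2014), every superreflexive space has metric Markov cotype $q$ for some finite $q$. Naor (2026) recently proved that Lipschitz maps from subsets of Hilbert space into $L_1$ extend, and OpenAI (2026) proved that $\ell_1$ has metric Markov cotype 2. Superreflexivity is therefore not necessary.

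The property need not pass to subspaces. Building on Kalton (2012), Mendel and Naor (2013) found a subspace of $\ell_1$ with no finite metric Markov cotype, for which extension from Hilbert space also fails. For $n$-dimensional subspaces of $\ell_1$ they placed the worst cotype 2 constant between $(\log n)^{1/4}$ and $(\log n)^{1/2}$. Their Question 1.16 asks whether the upper bound is attained.

Their example contains the spaces $\ell_1^n$ uniformly. It thus leaves open whether nontrivial type implies finite metric Markov cotype. We know of no earlier counterexample.

### 1.2 Motivation of Approach

The objective (1) resembles the penalty in the targeted fused ridge estimation of Bilgrau et al. (2020), whose terminology we use. There, each class has its own target, a weighted *penalty graph* specifies which classes are fused, and the penalty acts on the deviations from the targets. Here there is no likelihood, and we treat the targets and the penalty graph as objects to be designed.

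Write $y_g=x_g+r_g$. Across an edge, the fusion term sees $(x_h-x_g)+(r_h-r_g)$. Attach linear measurements to the edges so that they nearly cancel at each node. Their sum then barely depends on the deviations $r_g$. If the targets make this sum large, no fit near the targets can have a small fusion term. The task is to arrange this while keeping the targets nearly constant along short walks.

Several ingredients are borrowed.

- Forcing a fit to follow a slowly varying signal is the mechanism behind Kalton's example.
- Homology covers were used in metric geometry by Arzhantseva et al. (2012). Projections onto cycle spaces were studied by Dilworth et al. (2020).
- Our spreading norms come from Brunel and Sucheston (1975, 1976).
- Lemma 9 is a finite form of the amenability of the order automorphisms of $\mathbb Q$ (Pestov, 1998).

We also recall a 2026 OpenAI preprint that derives superreflexivity from nontrivial Markov *type* by combining spreading norms with almost invariant ordered laws. We could not consult it and use none of its results, but that combination should be credited to it.

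### 1.3 Overview

Section 2 states the problem and the two main results. Section 3 constructs the penalty graphs and targets. Section 4 treats spaces of nontrivial type and Lipschitz extension. Section 5 discusses what remains open. Proofs are collected in Appendix A.

### 1.4 Notation

We write $[N]=\{1,\dots,N\}$. The symbols $c,C$ denote positive absolute constants, and $c_q,C_q$ may depend on $q$. We let $e(\ell_2,X)$ be the infimum of those $K$ such that every $L$-Lipschitz map from a subset of $\ell_2$ into $X$ has a $KL$-Lipschitz extension to $\ell_2$.

## 2. Targeted Fusion in a Banach Space

### 2.1 A General Penalized Problem

Let $\xi_0,\xi_1,\dots$ be the stationary chain with transition matrix $A$. For a fit $y$ with deviations $r=y-x$, put

$$
\rho_q^q=\mathbb E\|r_{\xi_0}\|^q,\qquad
\eta_q^q=\mathbb E\|y_{\xi_1}-y_{\xi_0}\|^q,\qquad
\Delta_q^q=\frac1t\sum_{s=1}^t\mathbb E\|x_{\xi_s}-x_{\xi_0}\|^q .
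$$

The constant $N_q(X)$ is the infimum of those $K$ such that every finite reversible chain, every $t$ and all targets admit a fit with

$$
\rho_q^q+t\,\eta_q^q\le K^q\Delta_q^q. \tag{2}
$$

This is the definition of Mendel and Naor (2013). We say that $X$ has *finite metric Markov cotype* if $N_q(X)<\infty$ for some $q\in[2,\infty)$.

Suppose that the identity of $Y$ factors as $Y\xrightarrow{U}X\xrightarrow{V}Y$ through bounded linear maps. Applying $U$ to the targets and $V$ to the fit gives

$$
N_q(Y)\le\|U\|\|V\|N_q(X). \tag{3}
$$

The same inequality holds for $e(\ell_2,\cdot)$.

### 2.2 Estimator and Properties

The *linear fused ridge estimator* is the solution of

$$
y_g-x_g+t\sum_ha_{gh}(y_g-y_h)=0,\qquad g\in[G]. \tag{4}
$$

Let $\Theta_q(X)$ be the least constant such that every $X$-valued martingale satisfies

$$
\sum_k\mathbb E\|Z_{k+1}-Z_k\|^q\le\Theta_q(X)^q\sup_k\mathbb E\|Z_k\|^q.
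$$

The following bound is essentially due to Ball (1992) and Mendel and Naor (2014).

**Proposition 1.** *The estimator (4) satisfies (2) with $K=C_q(1+\Theta_q(X))$.*

Our first main result says that, over subspaces of $\ell_1$, no nonlinear fit has a better worst-case order.

**Proposition 2.** *For every $q\ge2$ and all sufficiently large $n$,*

$$
c\,(\log n)^{1/q}\le\sup\{N_q(X):X\subset\ell_1,\ \dim X=n\}\le C_q(\log n)^{1/q}.
$$

*The upper bound is achieved by (4).*

The case $q=2$ answers Question 1.16 of Mendel and Naor (2013) affirmatively. Our second main result replaces $\ell_1$ by an arbitrary space.

**Proposition 3.** *A Banach space is superreflexive if and only if each of its closed subspaces has finite metric Markov cotype.*

## 3. Penalty and Target Selection

Two designs are needed. The first applies to spaces that contain $\ell_1^n$ uniformly. The second covers all other non-superreflexive spaces.

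### 3.1 Targets Built from Cycles

Fix an integer $\gamma\ge3$. Take a 4-regular graph of girth at least $\gamma$ on at most $C^\gamma$ vertices, and add edges for as long as the girth stays at least $\gamma$. The resulting graph $(V,E)$ is connected, has diameter at most $\gamma$, and satisfies $|E|\ge2|V|$.

Let $X_\gamma\subset\ell_1(E)$ be its space of *circulations*. These are the antisymmetric functions on oriented edges whose outgoing values sum to zero at every vertex. The norm counts each unoriented edge once.

Choose a rooted shortest-path tree, and let $P_v$ be the unit flow along the tree from the root to $v$. For an edge $e$ oriented from $v$ to $v'$, let $\mathbf 1_e$ be the unit flow along $e$ and set

$$
C_e=P_v+\mathbf 1_e-P_{v'}\in X_\gamma .
$$

Then $C_e=0$ on tree edges and $C_e(e)=1$ on all others. Let $F$ be the set of non-tree edges, each with a fixed orientation. Note that $|F|\ge|E|/2$.

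The classes are the pairs $(v,z)\in V\times\{0,\dots,m\}^F$, with weights proportional to $\deg v$ and targets

$$
x_{(v,z)}=\sum_{e\in F}z_eC_e .
$$

The chain crosses a uniformly chosen edge at $v$. Crossing $e\in F$ raises or lowers $z_e$ by one, according to the direction. If this would leave the box, the move is *blocked* and the chain stays where it is. This chain is reversible.

**Proposition 4.** *For every $q\ge2$, $N_q(X_\gamma)\ge\gamma^{1/q}/6$.*

### 3.2 Targets Built from Staircases

Read a finitely supported sequence $u$ as a list $(0,u(1),\dots,u(N),0)$. We call a norm on such sequences an *order norm* if it has the following properties:

- Repeating an entry of the list leaves the norm unchanged.
- Deleting an interior entry does not increase the norm.
- The list $(0,1,0)$ has norm 1.

An order norm also applies to compactly supported step functions on $\mathbb R$, through their lists of successive values. Let $E_N$ be the space of sequences supported in $[N]$. Let $b_k$ be the indicator of $\{2k\}$, and put

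$$
\varphi(M)=\|b_1+\dots+b_M\|.
$$

Choose increasing bijections $f_1,f_2$ of $\mathbb R$ that commute with translation by 1 and satisfy

$$
f_1(0)=0,\quad f_1(\tfrac14)=\tfrac34,\qquad
f_2(\tfrac12)=\tfrac12,\quad f_2(\tfrac34)=\tfrac54 .
$$

Each has fixed points at unit spacing, so each moves every point by less than 1. Fix $M\ge1$ and define

$$
D_0=\tfrac14\mathbb Z\cap[0,M+1],\qquad
D_{j+1}=D_j\cup\bigcup_{i=1,2}\bigl(f_iD_j\cup f_i^{-1}D_j\bigr).
$$

The classes are strictly increasing maps $\sigma:D_M\to[N]$. Their targets are the staircases

$$
x_\sigma(j)=\#\{k\in[M]:\sigma(k)\le j\},\qquad j\in[N].
$$

By Lemma 9 below, for large $N$ there is a random strictly increasing map $\kappa:D_{M+1}\to[N]$ with the following property. The laws $\mu_0,\mu_1,\mu_2$ of

$$
\sigma_0=\kappa|_{D_M},\qquad \sigma_i=\kappa\circ f_i|_{D_M}\quad(i=1,2)
$$

satisfy

$$
\|\mu_i-\mu_0\|_1\le\frac1{16M^2}. \tag{5}
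$$

Choose $i\in\{1,2\}$ uniformly, and let $(\xi_0,\xi_1)$ be the pair $(\sigma_0,\sigma_i)$ in random order. This symmetric law defines a reversible chain on the support of

$$
\pi=\tfrac12\mu_0+\tfrac14\mu_1+\tfrac14\mu_2 .
$$

Its penalty graph joins two classes when a transition between them has positive probability.

**Proposition 5.** *For every order norm and every $M$ there is an $N$ such that, for all $q\ge2$,*

$$
N_q(E_N)\ge\frac1{42}\min\Bigl\{\frac M{\varphi(M)},\ \varphi(M)^{1/q}\Bigr\},
\qquad
e(\ell_2,E_N)\ge\frac1{20}\min\Bigl\{\frac M{\varphi(M)},\ \frac{\varphi(M)}{\sqrt M}\Bigr\}.
$$

## 4. Applications

Let $v_1$ be the space of sequences with finite norm $|u(1)|+\sum_j|u(j+1)-u(j)|$. For $1<p<\infty$, consider the real interpolation space

$$
V_p=(v_1,\ell_\infty)_{1-1/p,\,2}.
$$

Pisier and Xu (1987) proved that $V_p$ has type 2 when $p>2$, and that it has cotype 2 and nontrivial type when $1<p<2$.

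**Proposition 6.** *No space $V_p$ has finite metric Markov cotype. Moreover, $e(\ell_2,V_p)=\infty$ for $1<p<2$.*

Thus type 2 does not imply finite metric Markov cotype. The nonlinear version of Maurey's theorem also fails for a range of cotype 2 that does not contain $\ell_1^n$ uniformly.

## 5. Discussion and Conclusion

We obtained lower bounds for (1) by choosing the penalty graph and the targets together. This gives the exact worst-case order for subspaces of $\ell_1$, and it identifies superreflexivity as the hereditary form of finite metric Markov cotype. The word "hereditary" cannot be dropped, because of $\ell_1$ itself.

Three questions remain open here. First, we do not know whether a space of nontrivial type that itself has finite metric Markov cotype must be superreflexive. Second, Proposition 3 does not match the exponent $q$ to the power type of uniform convexity. Third, Proposition 2 does not determine the worst value of $e(\ell_2,X)$ over $n$-dimensional subspaces of $\ell_1$.

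## Appendix A. Results and Proofs

### A.1 Supporting Results

**Lemma 7** (known results).

1. (Pisier, 1975; Mendel and Naor, 2014, Section 6.) *A superreflexive space has $\Theta_q<\infty$ for some $q\ge2$. If a norm satisfies*
$$
\|a\|^q+\beta\|b\|^q\le\tfrac12\bigl(\|a+b\|^q+\|a-b\|^q\bigr)\quad\text{for all }a,b, \tag{6}
$$
*then $\Theta_q^q\le C_q/\beta$.*
2. (Ball et al., 1994.) *For $1<p\le2$, the norm of $\ell_p$ satisfies (6) with $q=2$ and $\beta=p-1$.*
3. (Talagrand, 1990.) *For $n\ge2$, every $n$-dimensional subspace of $\ell_1$ is 2-isomorphic to a subspace of $\ell_1^k$ with $k\le Cn\log n$.*
4. (Brunel and Sucheston, 1975, 1976.) *In every non-superreflexive space one can finitely represent a space with a basis $(e_j)$ such that inserting zero coefficients preserves the norm, and replacing two adjacent coefficients by their sum does not increase it.*
5. (Erdős and Sachs, 1963.) *There are 4-regular graphs of girth at least $\gamma$ on at most $C^\gamma$ vertices.*

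In item 4, set $u(0)=0$. The expression $\|\sum_{j\ge1}(u(j)-u(j-1))e_j\|$ is then, after scaling, an order norm. Indeed, repeating an entry inserts a zero coefficient, and deleting an entry merges two coefficients.

**Lemma 8.** *Every order norm has the following properties.*

1. *$|u(j)|\le\|u\|$ for all $j$, and $1\le\varphi(M)\le M$.*
2. *For all real $d_1,\dots,d_M$,*
$$
\max\Bigl\{\max_k|d_k|,\ \frac{\varphi(M)}{4M}\sum_k|d_k|\Bigr\}\le\Bigl\|\sum_kd_kb_k\Bigr\|\le2\varphi(M)\max_k|d_k| .
$$
3. *If $j_1<j_1'<j_2<\dots<j_M'$, then*
$$
\Bigl|\sum_{k=1}^M\bigl(u(j_k')-u(j_k)\bigr)\Bigr|\le\frac{4M}{\varphi(M)}\|u\|.
$$

*Proof.* Item 1 follows by deleting entries and by the triangle inequality.

Setting some of the $d_k$ to zero does not increase $\|\sum d_kb_k\|$. A sum with coefficients $\pm1$ therefore has norm at most $2\varphi(M)$, and convexity gives the upper bound in item 2.

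Next, average the vectors $\sum_kd_kb_{k+j}$ over $j=0,\dots,2M-2$. They all have the same norm. In the average, each of $b_M,\dots,b_{2M-1}$ has coefficient $(\sum_kd_k)/(2M-1)$. Removing the other terms gives

$$
\varphi(M)\Bigl|\sum_kd_k\Bigr|\le2M\Bigl\|\sum_kd_kb_k\Bigr\|. \tag{7}
$$

Applying (7) to the positive and the negative coefficients separately completes item 2.

For item 3, put $a_k=u(j_k)$ and $a_k'=u(j_k')$. The lists

$$
(0,a_1,a_1',a_1',a_2,a_2',a_2',\dots,0),\qquad
(0,a_1,a_1,a_1',a_2,a_2,a_2',\dots,0)
$$

both have norm at most $\|u\|$. Their difference has the norm of $\sum_k(a_k'-a_k)b_k$. Now apply (7). ∎

**Lemma 9.** *Let $B_0,B_1,B_2$ be subsets of equal size of a finite ordered set $D$, and let $\varepsilon>0$. For large $N$ there is a random strictly increasing map $\kappa:D\to[N]$ such that the laws of $\kappa(B_1)$ and $\kappa(B_2)$ are within $\varepsilon$ of the law of $\kappa(B_0)$ in $\ell_1$ distance.*

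*Proof.* By the minimax theorem, the least possible sum of the two distances equals

$$
\max_{h_1,h_2}\ \min_\kappa\ \sum_{i=1,2}\bigl[h_i(\kappa(B_i))-h_i(\kappa(B_0))\bigr].
$$

Here $h_1,h_2$ range over the $[-1,1]$-valued functions on $|B_0|$-element subsets of $[N]$, and $\kappa$ is deterministic.

Split $[-1,1]$ into intervals of length at most $\varepsilon/2$. Color each subset by the two intervals that contain its values under $h_1$ and $h_2$. The number of colors depends only on $\varepsilon$. For large $N$, Ramsey's theorem gives a homogeneous set of size $|D|$. Mapping $D$ onto it makes the displayed sum at most $\varepsilon$. ∎

To obtain (5), take $D=D_{M+1}$, $B_0=D_M$ and $B_i=f_iD_M$. An increasing map is determined by its range.

### A.2 Proofs and Additional Results

**Proof of Proposition 1.** Let $\tau$ be independent of the chain, with $\mathbb P(\tau=k)=t^k/(t+1)^{k+1}$ for $k\ge0$. Conditioning on the first step shows that $y_g=\mathbb E[x_{\xi_\tau}\mid\xi_0=g]$ solves (4).

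Put $d(s)=(\mathbb E\|x_{\xi_s}-x_{\xi_0}\|^q)^{1/q}$. Stationarity gives $d(s)\le d(s')+d(|s-s'|)$. Averaging over $s'\in[t]$ shows that $d(s)\le3\Delta_q$ for $s\le t$. Hence $d(s)\le3\lceil s/t\rceil\Delta_q$ for all $s$, and

$$
W:=\mathbb E\|x_{\xi_\tau}-x_{\xi_0}\|^q\le C_q\Delta_q^q .
$$

Jensen's inequality gives $\rho_q^q\le W$.

Let $Z_k$ be the conditional expectation of $x_{\xi_\tau}-x_{\xi_0}$ given $\xi_0,\dots,\xi_k$ and the events $\{\tau=j\}$, $j<k$. On $\{\tau>k\}$ we have $Z_{k+1}-Z_k=y_{\xi_{k+1}}-y_{\xi_k}$. Since $\sum_{k\ge0}\mathbb P(\tau>k)=t$,

$$
t\,\eta_q^q\le\sum_k\mathbb E\|Z_{k+1}-Z_k\|^q\le\Theta_q(X)^qW. \qquad ∎
$$

**Proof of Proposition 4.** Take $t=\gamma$. A move along an oriented edge $e$ changes the target by $C_e$. Along a walk, the tree paths in these increments telescope. After $s\le\gamma$ steps the target has therefore changed by at most $s+2\gamma$, and so $\Delta_q\le3\gamma$.

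Let $K>N_q(X_\gamma)$, and choose a fit satisfying (2). Then

$$
\rho_2\le3\gamma K,\qquad \eta_1\le3K\gamma^{1-1/q}. \tag{8}
$$

Let $e$ be the oriented edge proposed at the first step. It is uniform and independent of $z$. We measure each increment on this edge. For the targets,

$$
\mathbb E(x_{\xi_1}-x_{\xi_0})(e)=\frac{|F|}{|E|}\cdot\frac m{m+1}\ge\frac m{2(m+1)} .
$$

Each deviation is a circulation, so $\mathbb E\,r_{\xi_0}(e)=0$. Reversing an unblocked move reverses $e$. Together these facts give

$$
\mathbb E(r_{\xi_1}-r_{\xi_0})(e)
=-2\,\mathbb E\bigl[\mathbf 1_{\rm unblocked}\,r_{\xi_0}(e)\bigr]
=2\,\mathbb E\bigl[\mathbf 1_{\rm blocked}\,r_{\xi_0}(e)\bigr].
$$

A move is blocked with probability at most $1/(m+1)$. The last expression is thus at most $2\rho_2/\sqrt{m+1}$ in absolute value.

Every circulation $w$ is a nonnegative combination of directed cycles that follow the signs of $w$. Each such cycle has at least $\gamma$ edges, so $\|w\|_1\ge\gamma|w(e)|$ for every $e$. Apply this to $w=y_{\xi_1}-y_{\xi_0}$ and use (8):

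$$
3K\gamma^{-1/q}\ge\frac{\eta_1}\gamma\ge\frac m{2(m+1)}-\frac{6\gamma K}{\sqrt{m+1}} .
$$

Neither $X_\gamma$ nor $K$ depends on $m$. Letting $m\to\infty$ proves the claim. ∎

**Proof of Proposition 2.** We have $\dim X_\gamma\le|V|^2\le C^{2\gamma}$. Choose $\gamma\ge c\log n$ so that this dimension is at most $n$. Enlarge $X_\gamma$ to dimension $n$ by an $\ell_1$-sum with some $\ell_1^k$. Proposition 4 and (3) give the lower bound.

For the upper bound, use Lemma 7.3 with $k\ge8$, and put $p=1+1/\log k$. The norms of $\ell_1^k$ and $\ell_p^k$ differ by an absolute constant factor. We claim that $\ell_p$ satisfies (6) with $\beta=2^{2-q}(p-1)$.

If $\|b\|\ge2\|a\|$, convexity shows that the right side of (6) is at least

$$
\|b\|^q\ge\|a\|^q+\tfrac34\|b\|^q .
$$

Otherwise, Lemma 7.2 shows that it is at least

$$
\bigl(\|a\|^2+(p-1)\|b\|^2\bigr)^{q/2}\ge\|a\|^q+(p-1)\|a\|^{q-2}\|b\|^2\ge\|a\|^q+\beta\|b\|^q .
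$$

Thus $\Theta_q(X)^q\le C_q\log n$, and Proposition 1 applies. ∎

The next two lemmas concern the design of Section 3.2. We abbreviate $\varphi=\varphi(M)$.

**Lemma 10.** *If a path of length $s$ in the penalty graph joins $\sigma$ to $\sigma'$, then $\|x_\sigma-x_{\sigma'}\|\le\varphi+s$. For any two classes, $\|x_\sigma-x_{\sigma'}\|\le M$.*

*Proof.* The difference of two targets is a sum of at most $M$ signed indicators of intervals. This gives the second bound, so we may assume that $s\le M$.

Adjacent classes satisfy $\sigma'=\sigma\circ f$ on $D_{M-1}$ for some $f\in\{f_1^{\pm1},f_2^{\pm1}\}$. By induction, the ends of the path satisfy $\sigma'=\sigma\circ\omega$ on $D_{M-s}$, where $\omega$ is a composition of $s$ such maps. In particular, $\omega(k)=k+\omega(0)$ for integers $k$, and $|\omega(0)|\le s$.

Write $\omega(0)=a+\alpha$ with $a\in\mathbb Z$ and $0\le\alpha<1$, so that $|a|\le s$. Up to repetitions, $x_\sigma-x_{\sigma'}$ has the same list of values as the following function of $\theta\in\mathbb R$:

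$$
\sum_{k=1}^M\bigl(\mathbf 1_{\theta\ge k}-\mathbf 1_{\theta\ge k+a}\bigr)
+\sum_{k=1}^M\mathbf 1_{k+a\le\theta<k+a+\alpha}.
$$

The first sum telescopes to $|a|$ signed indicators of intervals. The second is zero or the indicator of $M$ separated intervals. Their norms are at most $s$ and $\varphi$, respectively. ∎

**Lemma 11.** *Every fit in $E_N$ satisfies*

$$
M\le6\rho_2+\frac{8M}\varphi\,\eta_1 .
$$

*Proof.* For $\theta\in D_0$, write $v_\sigma(\theta)=y_\sigma(\sigma(\theta))$. With sums over $k=0,\dots,M-1$, define

$$
\begin{aligned}
P_1(\sigma)&=\sum_k\bigl[v_\sigma(k+\tfrac34)-v_\sigma(k)\bigr],&
Q_1(\sigma)&=\sum_k\bigl[v_\sigma(k+\tfrac14)-v_\sigma(k)\bigr],\\
P_2(\sigma)&=\sum_k\bigl[v_\sigma(k+\tfrac54)-v_\sigma(k+\tfrac12)\bigr],&
Q_2(\sigma)&=\sum_k\bigl[v_\sigma(k+\tfrac34)-v_\sigma(k+\tfrac12)\bigr].
\end{aligned}
$$

We estimate three combinations of these sums.

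*At one class.* The sums telescope, and the target rises by $M$ between $\sigma(\frac14)$ and $\sigma(M+\frac14)$. By Lemma 8.1,

$$
\sum_{i=1,2}(P_i-Q_i)(\sigma)=v_\sigma(M+\tfrac14)-v_\sigma(\tfrac14)\ge M-2\|r_\sigma\|.
$$

Since $\mu_0\le2\pi$, it follows that

$$
\sum_i\mathbb E\bigl[P_i(\sigma_0)-Q_i(\sigma_0)\bigr]\ge M-4\rho_2. \tag{9}
$$

*Across an edge.* The map $f_i$ sends the points used in $Q_i$ to the corresponding points used in $P_i$. Also $\sigma_i(\theta)=\kappa(f_i\theta)=\sigma_0(f_i\theta)$ for these points $\theta$. Hence $P_i(\sigma_0)-Q_i(\sigma_i)$ is a sum of increments of $y_{\sigma_0}-y_{\sigma_i}$ over $M$ disjoint intervals. Lemma 8.3 gives

$$
\sum_i\mathbb E\bigl[P_i(\sigma_0)-Q_i(\sigma_i)\bigr]
\le\frac{4M}\varphi\sum_i\mathbb E\|y_{\sigma_0}-y_{\sigma_i}\|
=\frac{8M}\varphi\,\eta_1. \tag{10}
$$

*Under a change of law.* The target $x_\sigma$ takes equal values at the two points of each pair in $Q_i(\sigma)$. Thus $|Q_i(\sigma)|\le2M\|r_\sigma\|$. Use the Cauchy–Schwarz inequality, (5), and the pointwise bound $|\mu_i-\mu_0|\le4\pi$:

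$$
\mathbb E\bigl[Q_i(\sigma_i)-Q_i(\sigma_0)\bigr]
\le2M\sum_\sigma|\mu_i(\sigma)-\mu_0(\sigma)|\,\|r_\sigma\|
\le2M\cdot\frac1{4M}\cdot2\rho_2=\rho_2. \tag{11}
$$

The left side of (9) is the left side of (10) plus the left sides of (11) for $i=1,2$. This proves the lemma. ∎

**Proof of Proposition 5.** *Cotype.* Take $t=\lceil\varphi\rceil$. Lemma 10 gives $\Delta_q\le3\varphi$. A fit satisfying (2) has $\rho_2\le3K\varphi$ and $\eta_1\le3K\varphi^{1-1/q}$. By Lemma 11,

$$
1\le18K\frac\varphi M+24K\varphi^{-1/q},
$$

which is the first claim.

*Extension.* Choose a root in each component of the penalty graph, and let $o(\sigma)$ be the root of the component of $\sigma$. Let $\mathcal C_\sigma$ be the family of edge sets whose set of odd-degree vertices is $\{\sigma\}\triangle\{o(\sigma)\}$. This family is nonempty.

Take orthonormal vectors $\mathbf e_\bullet$ in $\ell_2$, indexed by the edges, the roots, and the pairs $(\sigma,S)$ with $S\in\mathcal C_\sigma$. Define

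$$
z_{\sigma,S}=\sqrt M\sum_{a\in S}\mathbf e_a+M\mathbf e_{o(\sigma)},\qquad
z'_{\sigma,S}=z_{\sigma,S}+\varphi\,\mathbf e_{(\sigma,S)}.
$$

We claim that $z'_{\sigma,S}\mapsto x_\sigma$ is $\sqrt2$-Lipschitz. Suppose that $\sigma\ne\sigma'$ lie at graph distance $s<\infty$, and take $S\in\mathcal C_\sigma$ and $S'\in\mathcal C_{\sigma'}$. Then $S\triangle S'$ contains a path from $\sigma$ to $\sigma'$. The squared distance between the two points is therefore at least $Ms+2\varphi^2$. By Lemma 10,

$$
\|x_\sigma-x_{\sigma'}\|^2\le\bigl(\varphi+\min\{s,M\}\bigr)^2\le2\varphi^2+2Ms .
$$

Points from different components are more than $M$ apart, while their targets differ by at most $M$. This proves the claim.

Let $\Phi:\ell_2\to E_N$ be an $L$-Lipschitz extension. Define $y_\sigma$ as the average of $\Phi(z_{\sigma,S})$ over $S\in\mathcal C_\sigma$. Then $\|y_\sigma-x_\sigma\|\le L\varphi$.

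For an edge $a$ joining $\sigma$ to $\sigma'$, the map $S\mapsto S\triangle\{a\}$ is a bijection from $\mathcal C_\sigma$ to $\mathcal C_{\sigma'}$. It moves $z_{\sigma,S}$ by $\sqrt M$, so $\|y_\sigma-y_{\sigma'}\|\le L\sqrt M$. Lemma 11 now gives

$$
1\le6L\frac\varphi M+8L\frac{\sqrt M}\varphi .
$$

Since $14\sqrt2<20$, the second claim follows. ∎

**Proof of Proposition 3.** If $X$ is superreflexive, Lemma 7.1 and Proposition 1 apply to each of its closed subspaces.

For the converse, we first show that every non-superreflexive space $Z$ has, for each $j\ge2$, a finite-dimensional subspace $Y$ with

$$
N_q(Y)\ge j\qquad\text{for all }q\in[2,j]. \tag{12}
$$

Lemma 7.4 provides an order norm whose spaces $E_N$ embed 2-isomorphically in $Z$. The function $\varphi$ is nondecreasing, so one of the following cases occurs.

- *$\varphi(M)\to\infty$ and $\varphi(M)/M\to0$.* Proposition 5 and (3) give (12).
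- *$\limsup_M\varphi(M)/M>0$.* By Lemma 8.2 and the triangle inequality, $Z$ contains the spaces $\ell_1^n$ with uniformly bounded distortion. Proposition 4 and (3) give (12).
- *$\varphi$ is bounded.* By Lemma 8.2, $Z$ contains the spaces $\ell_\infty^M$ uniformly. Since $\ell_1^n$ embeds isometrically in $\ell_\infty^{2^n}$, Proposition 4 again gives (12).

Now let $X$ be non-superreflexive. Its closed subspaces of finite codimension are also non-superreflexive. We choose a decreasing sequence $Z_2=X,Z_3,\dots$ of such subspaces, and finite-dimensional spaces $Y_j\subset Z_j$ satisfying (12).

Given $Y_2,\dots,Y_j$, take finitely many norm-one functionals that norm $Y_2+\dots+Y_j$ within a factor of 2. Let $Z_{j+1}$ be the intersection of $Z_j$ with their kernels. Then

$$
\|y\|\le2\|y+z\|\qquad\text{for }y\in Y_2+\dots+Y_j\text{ and }z\in Z_{j+1}.
$$

In the closed span $Y$ of all the $Y_j$, the projections onto the partial sums have norm at most 2. Each $Y_j$ is therefore 4-complemented in $Y$. By (3) and (12), $N_q(Y)\ge j/4$ for every $j\ge q$. Hence $N_q(Y)=\infty$ for every $q\ge2$. ∎

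**Proof of Proposition 6.** Repeating an entry and deleting an entry are linear contractions on both $v_1$ and $\ell_\infty$. By interpolation they are contractions on $V_p$. A repetition is undone by a deletion, so it preserves the norm. After scaling, the norm of $V_p$ is thus an order norm on finitely supported sequences.

The vector $b_1+\dots+b_M$ has norm $2M$ in $v_1$ and norm 1 in $\ell_\infty$. The functional $u\mapsto\sum_{k\le M}(u(2k)-u(2k-1))$ takes the value $M$ on this vector. Its norm is at most 1 on $v_1$ and at most $2M$ on $\ell_\infty$. Interpolating both pairs of bounds shows that $\varphi(M)$ is comparable to $M^{1/p}$, with constants depending only on $p$.

Truncation to the first $N$ coordinates has norm at most 2 on both spaces, so $E_N$ is 2-complemented in $V_p$. Apply (3) and Proposition 5, and let $M\to\infty$. The first lower bound diverges for every $p\in(1,\infty)$ and $q\ge2$. The second diverges when $1<p<2$. ∎
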